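\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}

\begin{document}

\title{Decidability forces rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a uniformly recurrent word can have a decidable first-order theory over Presburger arithmetic only if its subshift is a finite-to-one extension of a rotation on a finite-dimensional compact group. The bound on the fibers is uniform over every class of words with a decidable theory, and an analogous statement holds for every ergodic measure of an arbitrary word. We also prove a Cobham-type theorem that assumes no self-similarity: two aperiodic uniformly recurrent words in the same decidable structure have commensurable groups of eigenvalues. As applications, we determine how far the decidability theorem for Sturmian words extends among semialgebraic codings of toral rotations and among tuples of Sturmian words, and we show that it fails for every nondegenerate exchange of three intervals.
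\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be an infinite word over a finite alphabet $\Sigma$, and let $\cN_w$ be the expansion of $(\N,<,+)$ by the predicates $\{n : w(n)=a\}$ for $a\in\Sigma$. Many questions about repetitions, borders and recurrence in $w$ are first-order sentences about $\cN_w$, so a decision procedure for this structure is a theorem-prover for $w$. Such procedures exist for automatic words \cite{Buechi,BHMV}, and for words attached to Pisot numeration systems and Pisot substitutions \cite{BH,CCDO}. Hieronymi, Ma, Oei, Schaeffer, Schulz and Shallit \cite{HMOSSS} went beyond single words and decided the common theory of all Sturmian words.

Each of these proofs starts from a numeration system in which an automaton can add. The proofs say nothing about the limits of the phenomenon, since another family of words might be decidable in a numeration system not yet found, or for an unrelated reason. The known examples do share a dynamical feature. Sturmian words code rotations of the circle, uniformly recurrent automatic words sit above odometers, and Pisot substitutions sit above rotations of tori and solenoids. In this paper we prove that decidability forces this feature.

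A single word may have an undecidable theory merely because it is not computable, as most Sturmian words do. The following notion removes this accident. A \textbf{theory} is a deductively closed set of sentences, and a structure is \textbf{tame}\footnote{This is unrelated to the use of the word in topological dynamics.} if it is a model of some decidable theory. Every structure with a decidable complete theory is tame, and by \cite{HMOSSS} so is $\cN_w$ for every Sturmian word $w$. If $\cN_w$ is not tame, then no class of words containing $w$ has a decidable theory, and neither does any expansion of $(\N,+)$ that defines $w$.

Let $\Omega(w)$ be the subshift of all $z\in\Sigma^{\Z}$ whose finite factors occur in $w$. If $w$ is uniformly recurrent, then $\Omega(w)$ is minimal. The dynamical notions in our main result are recalled in Section~\ref{sec:prelim}.

\begin{thmA}
For every decidable theory $\cT$ there is $K\in\N$ such that the following hold for every word $w$ with $\cN_w\models\cT$.
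\begin{enumerate}
\item[(i)] Every minimal subshift $X\subseteq\Omega(w)$ is an at most $K$-to-one extension of a rotation on a compact abelian group of dimension less than $K$.
\item[(ii)] Every ergodic invariant probability measure on $\Omega(w)$ is an at most $K$-point extension of its Kronecker factor.
\end{enumerate}
\end{thmA}

Theorem A makes no assumption on how $w$ is generated or on how $\cT$ is decided. For Sturmian words, (i) and (ii) hold with $K=2$. In general, (i) shows that a tame aperiodic uniformly recurrent word has infinitely many eigenvalues. Our second result says that a tame structure has room for only one such rotation, up to finite index. We write $\cN_{w,w'}$ for the expansion of $(\N,<,+)$ by two words, and $E(X)$ for the group of continuous eigenvalues of a minimal subshift $X$.

\begin{thmB}
Suppose that $\cN_{w,w'}$ is tame. Let $X\subseteq\Omega(w)$ and $Y\subseteq\Omega(w')$ be infinite minimal subshifts. Then $E(X)\cap E(Y)$ has finite index in both $E(X)$ and $E(Y)$.
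\end{thmB}

This is a relative of the logical forms of Cobham's theorem due to Villemaire \cite{Vil}, B\`es \cite{Bes}, and Hieronymi and Schulz \cite{HS}, which give undecidability for automatic sets in two independent bases. Theorem B does not contain those results, because it sees neither sparse sets nor the difference between bases with the same prime divisors. On the other hand, it applies to arbitrary aperiodic uniformly recurrent words, with no automaton or substitution behind them.

Combined with \cite{HMOSSS}, our obstructions locate the boundary of decidability in three classical generalizations of Sturmian words. Set $\T:=\R/\Z$. A subset of $\T^d$ is \textbf{semialgebraic} if its preimage in $[0,1]^d$ is.

\begin{thmC}\leavevmode
\begin{enumerate}
\item[(i)] Let $1,\alpha_1,\dots,\alpha_d$ be linearly independent over $\Q$, let $c:\T^d\to\Sigma$ have semialgebraic fibers, and suppose that $c$ is continuous at $\rho+n\alpha$ for all $n\in\N$. Set $w(n):=c(\rho+n\alpha)$. Then $\cN_w$ is tame if and only if $w$ is a coding of an irrational rotation of the circle by finitely many arcs.
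\item[(ii)] The expansion of $(\N,<,+)$ by Sturmian words of slopes $\alpha_1,\dots,\alpha_r$ is tame if and only if $1,\alpha_1,\dots,\alpha_r$ span a two-dimensional vector space over $\Q$.
\item[(iii)] Let $w$ be the itinerary of a point under an exchange of three intervals with permutation $(3,2,1)$ that satisfies Keane's condition. Then $\cN_w$ defines multiplication. The same holds for almost every interval exchange whose permutation is irreducible and not a rotation.
\end{enumerate}
\end{thmC}

Addition is essential here. Without it, large classes of toric and $S$-adic words have decidable monadic second-order theories \cite{toric,BKV}. With it, the undecidability results known to us rely on the arithmetic of the particular predicate. Besides the work on automatic sets, these include the theorem of Hieronymi and Tychonievich \cite{HT} that $(\R,<,+,\Z,\alpha\Z,\beta\Z)$ defines multiplication when $1,\alpha,\beta$ are linearly independent over $\Q$, and Konieczny's theorem \cite{Kon} on certain quadratic generalized polynomials; see also Karimov, Nieuwveld and Ouaknine \cite{KNO}. Theorem C(ii) obtains undecidability from a reduct of the structure in \cite{HT}, and Corollary~\ref{cor:poly} treats codings of polynomial orbits of every degree at least two.

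We outline the proof. A position in $w$ determines a long word, which we regard as a tape. Suppose that a formula selects certain times on this tape, and that however much of the tape has been fixed, we can extend it so that any one of $K$ given patterns appears at a later selected time. Patterns at different times can be compared using addition. Hence a bounded number of positions can store an arbitrary graph on $K$ vertices, and decidability bounds $K$. Three ways of selecting times then give three finiteness theorems.

Some of the ingredients have precedents. Storing information in successive close approaches of an orbit is an idea from \cite{HT}. Our markers are a discrete analogue of the way Hieronymi and Walsberg \cite{HW} obtain monadic quantification from a dense $\omega$-orderable set. The link between sensitivity and rotations in Section~\ref{sec:structure} is known in dynamics \cite{McM,Aus2,SYZ,HLY}, and we include short proofs of the forms we need.

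\section{Preliminaries}\label{sec:prelim}

\subsection{Subshifts}
Alphabets are finite and linearly ordered. For a word $z$ we write $z[i,j]$ for $z(i)\cdots z(j)$, and $S$ denotes the shift, $(Sz)(n)=z(n+1)$. A \textbf{subshift} is a nonempty closed set $Z\subseteq\Sigma^\Z$ with $SZ=Z$. Let $L(Z)$ be the set of finite factors of its points, and $L_k(Z)$ the set of those of length $k$. For $z\in Z$ set
\[
[z]_d:=\{y\in Z : y[-d,d]=z[-d,d]\}.
\]
A word $v$ is \textbf{right special} if $va\in L(Z)$ for at least two letters $a$. Suffixes of right special words are right special.

We call $Z$ \textbf{transitive} if for all $v,v'\in L(Z)$ there is $s$ with $vsv'\in L(Z)$, and \textbf{minimal} if it contains no smaller subshift. Minimal subshifts and supports of ergodic measures are transitive. In a minimal subshift all forward and backward orbits are dense, and if it is infinite, then it has no periodic point.

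\subsection{Rotations}
Let $X$ be minimal. An \textbf{eigenvalue} of $X$ is a complex number $\lambda$ such that $f\circ S=\lambda f$ for some continuous $f\neq0$. Then $|\lambda|=1$ and $|f|$ is constant. The eigenvalues form a group $E(X)$.

\begin{fact}[see \cite{Aus}]\label{fact:mef}
There are a compact metrizable abelian group $G$, an element $\alpha\in G$ with $\Z\alpha$ dense, and a continuous surjection $\pi:X\to G$ with $\pi(Sx)=\pi(x)+\alpha$, such that:
\begin{enumerate}
\item[(a)] $\chi\mapsto\chi(\alpha)$ is an isomorphism from the dual group of $G$ onto $E(X)$;
\item[(b)] every continuous map from $X$ to a metric space that intertwines $S$ with an isometry is constant on the fibers of $\pi$.
\end{enumerate}
\end{fact}

The map $\pi$ is the \textbf{maximal equicontinuous factor} of $X$. Its measurable counterpart is the \textbf{Kronecker factor} of an ergodic measure $\nu$, that is, the factor generated by the measurable eigenfunctions. It is a rotation $g\mapsto g+\alpha$ of a compact abelian group with Haar measure, where $\Z\alpha$ is dense. Write $\nu=\int\nu_g\,dg$ for the disintegration over it. We say that $\nu$ is an \textbf{at most $K$-point extension} of its Kronecker factor if almost every $\nu_g$ is supported on at most $K$ points.

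\begin{fact}[Koopman--von Neumann; see \cite{Fur}]\label{fact:kvn}
For all Borel sets $A$ and $B$, the difference
\[
\nu(A\cap S^{-n}B)-\int\nu_g(A)\,\nu_{g+n\alpha}(B)\,dg
\]
tends to $0$ along a set of $n\in\N$ of density one.
\end{fact}

\begin{fact}[Hurewicz; see {\cite[\S1.12]{Eng}}]\label{fact:hur}
If a zero-dimensional compact metric space maps continuously onto a metric space $G$ with fibers of size at most $K$, then $\dim G\le K-1$.
\end{fact}

\subsection{Finite words as structures}
We regard a finite word $u$ as a structure with universe $\{0,\dots,|u|-1\}$, the order, the graph of addition, and a predicate for each letter. In this structure one formula expresses that two factors, given by their positions and their length, lie inside $u$ and are equal.

Let $Z$ be transitive. A word $u\in L(Z)$ is \textbf{$m$-complete} if every word of $L_{2m+1}(Z)$ occurs in it. Such words exist by transitivity. A word of length at most $2m+1$ occurs in an $m$-complete word if and only if it belongs to $L(Z)$.

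We will work with subshifts $Z\subseteq\Omega(w)\times\Omega(w')$ over a product alphabet. A single word is the case where the alphabet of $w'$ has one letter. Every $u\in L(Z)$ is a pair consisting of a factor of $w$ and a factor of $w'$. So the structure $u$ is definable in $\cN_{w,w'}$ by fixed formulas with three parameters, namely the two starting positions and the length.

\begin{fact}[Trakhtenbrot; see \cite{BGG}]\label{fact:trakh}
In the signature of one binary relation, no computable set of sentences contains every valid sentence and omits every sentence that fails in some finite structure.
\end{fact}

\section{Storing finite relations in a word}\label{sec:store}

Throughout this section $Z$ is an infinite transitive subshift.

\subsection{Markers}
We first store a sparse set of numbers in a single word. Let $b\in L(Z)$. A number $d<|b|$ is a \textbf{marker} of $b$ if $b(0)\cdots b(d-1)\,a\in L(Z)$ for some letter $a<b(d)$. Thus the markers are the places where $b$ does not continue with the least possible letter.

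\begin{lem}\label{lem:marker}
Let $b\in L(Z)$ and $D\in\N$. Then $b$ is a prefix of a word $b'\in L(Z)$ whose markers are those of $b$ together with exactly one further number $d$, and $d\ge D$.
\end{lem}

\begin{proof}
Extend $b$ to an infinite word $r$ by always appending the least letter that keeps the word in $L(Z)$. This creates no markers. If $r$ has a right special prefix of length $d\ge\max(D,|b|)$, we append a larger admissible letter to that prefix and are done.

Otherwise $r$ has a nonempty prefix $c$ such that $r$ is the only infinite extension of $c$ with all factors in $L(Z)$. By transitivity $csc\in L(Z)$ for some $s$. Then $csc$ is a prefix of $r$, and uniqueness gives $r=csr$. So $r$ is periodic. By transitivity again, every word of $L(Z)$ occurs in $r$. Hence $Z$ is finite, a contradiction.
\end{proof}

\subsection{Clocks}
A clock turns a marker into a time at which a point of $Z$ is read.

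\begin{defi}\label{def:clock}
Let $\theta(x,d,n,\bar p)$ be a formula in the signature of finite words. A set $C\subseteq Z\times\N\times\N$ is a \textbf{clock defined by $\theta$} if for every $k$ there is $m\ge k$ with the following property. For every $m$-complete word $u$ there is a tuple $\bar p$ such that
\[
u\models\theta(x,d,n,\bar p)\quad\text{if and only if}\quad(z,d,n)\in C
\]
whenever $d,n\le k$, $z\in Z$ and $u[x-m,x+m]=z[-m,m]$.

We let $\tau(z,d)$ be the least $n$ with $(z,d,n)\in C$, if there is one.
\end{defi}

If $m$ has this property, then so does every larger number. For $d,n\le k$, whether $(z,d,n)\in C$ depends only on $z[-m,m]$. In particular, the sets $\{z:\tau(z,d)=n\}$ are open.

\begin{defi}
A set $F\subseteq L_{2\ell+1}(Z)$ is \textbf{steerable} by $C$ if the following holds for every nonempty open $U\subseteq Z$ and every $v\in F$. For all sufficiently large $d$ there is $z\in U$ such that $n=\tau(z,d)$ is defined and $z[n-\ell,n+\ell]=v$.
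\end{defi}

\begin{lem}\label{lem:store}
For every formula $\theta$ there is a formula $\varphi(y,y',\bar q)$, depending only on $\theta$ and the alphabet, with the following property. Let $F\subseteq L_{2\ell+1}(Z)$ be steerable by a clock defined by $\theta$, and let $R\subseteq F\times F$. Then for all sufficiently large $m$ and every $m$-complete word $u$ there is $\bar q$ such that
\[
u\models\varphi(y,y',\bar q)\quad\text{if and only if}\quad\big(u[y-\ell,y+\ell],\,u[y'-\ell,y'+\ell]\big)\in R.
\]
Here the right side includes the condition that both factors lie inside $u$.
\end{lem}

\begin{proof}
List the elements of $R$ as $(v_1,v_1'),\dots,(v_t,v_t')$. We construct words $b_i\in L(Z)$ with markers $d_1,\dots,d_i$, and nonempty open sets $U_i,U_i'$. Let $b_0$ be empty and $U_0=U_0'=Z$. Given the objects with index $i-1$, use Lemma~\ref{lem:marker} to extend $b_{i-1}$ to $b_i$, with a new marker $d_i$ so large that the definition of steerability applies to both $(U_{i-1},v_i)$ and $(U'_{i-1},v_i')$. Set
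\[
U_i:=\{z\in U_{i-1} : n=\tau(z,d_i)\text{ is defined and }z[n-\ell,n+\ell]=v_i\},
\]
and define $U_i'$ in the same way from $U'_{i-1}$ and $v_i'$. These sets are open and nonempty. Finally choose $z\in U_t$ and $z'\in U_t'$.

Let $k$ bound all $d_i$, $\tau(z,d_i)$ and $\tau(z',d_i)$. Let $m\ge\max(k+\ell,|b_t|)$ be as in Definition~\ref{def:clock}, let $u$ be $m$-complete, and take the corresponding $\bar p$. Let $x$ and $x'$ be the centers of occurrences of $z[-m,m]$ and $z'[-m,m]$ in $u$, and let $s$ be the starting position of an occurrence of $b_t$. Since $u$ is $m$-complete, the markers of $b_t$ are defined in $u$ from $s$ and $|b_t|$ by a fixed formula.

Set $\bar q:=(s,|b_t|,x,x',\ell,\bar p)$. Let $\varphi(y,y',\bar q)$ say that there are a marker $d$ of $b_t$ and numbers $n,n'$ such that
\begin{itemize}
\item $n$ is least with $\theta(x,d,n,\bar p)$, and $n'$ is least with $\theta(x',d,n',\bar p)$;
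\item $u[y-\ell,y+\ell]=u[x+n-\ell,x+n+\ell]$;
\item $u[y'-\ell,y'+\ell]=u[x'+n'-\ell,x'+n'+\ell]$.
\end{itemize}
For $d=d_i$ the first condition gives $n=\tau(z,d_i)$ and $n'=\tau(z',d_i)$. The other two then say that the factors centered at $y$ and $y'$ are $v_i$ and $v_i'$.
\end{proof}

\begin{prop}\label{prop:bound}
For every decidable theory $\cT$ and every formula $\theta$ there is $K$ with the following property. If $\cN_{w,w'}\models\cT$, if $Z\subseteq\Omega(w)\times\Omega(w')$ is infinite and transitive, and if $F$ is steerable by a clock on $Z$ defined by $\theta$, then $|F|\le K$.
\end{prop}

\begin{proof}
Take $\varphi$ from Lemma~\ref{lem:store}. Given a finite word $u$ and tuples $\bar q_0,\bar q_1$, let
\[
D:=\{y : u\models\varphi(y,y,\bar q_0)\wedge\forall y'<y\ \neg\varphi(y,y',\bar q_0)\},
\]
and equip $D$ with the binary relation defined by $\varphi(y,y',\bar q_1)$. For a sentence $\sigma$ about one binary relation, let $\sigma^*$ be the sentence in the signature of $\cN_{w,w'}$ saying that, for all choices of $\bar q_0$, $\bar q_1$ and of the three parameters describing $u$, this structure is empty or satisfies $\sigma$. The map $\sigma\mapsto\sigma^*$ is computable. If $\sigma$ is valid, then $\sigma^*$ is valid, and so $\sigma^*\in\cT$.

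Suppose that no $K$ works, and that $\sigma$ fails in some finite structure. Choose $w,w',Z,F$ as in the statement with $F$ at least as large as that structure. We may take the structure to be $(F_0,R)$ with $F_0\subseteq F$. By Lemma~\ref{lem:store}, in one sufficiently complete word $u$ we find $\bar q_0$ for the diagonal of $F_0$ and $\bar q_1$ for $R$. Then $D$ consists of the centers of the first occurrences of the words of $F_0$, and the structure on $D$ is isomorphic to $(F_0,R)$. Hence $\sigma^*$ fails in $\cN_{w,w'}$, and $\sigma^*\notin\cT$. Thus the computable set $\{\sigma:\sigma^*\in\cT\}$ contradicts Fact~\ref{fact:trakh}.
\end{proof}

\section{Three clocks}\label{sec:clocks}

\subsection{Waiting for uncertainty}
Let $Z$ be infinite and transitive. For $U\subseteq Z$ and $\ell,n\in\N$ set
\[
F_\ell(U,n):=\{z[n-\ell,n+\ell] : z\in U\}.
\]
A set $F\subseteq L_{2\ell+1}(Z)$ is \textbf{sensitive} if for every nonempty open $U$ there is $n\in\N$ with $F\subseteq F_\ell(U,n)$. In other words, after any finite observation there is a time at which all patterns in $F$ are still possible.

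\begin{lem}\label{lem:sens}
There is a formula $\theta_1$, depending only on the alphabet, such that every sensitive set is steerable by a clock defined by $\theta_1$.
\end{lem}

\begin{proof}
We may assume that $F$ is a maximal sensitive subset of $L_{2\ell+1}(Z)$. We first describe $F$ by a bounded number of parameters. For each of the finitely many $F'$ with $F\subsetneq F'\subseteq L_{2\ell+1}(Z)$, choose a nonempty open set $U_{F'}$ such that $F'\not\subseteq F_\ell(U_{F'},n)$ for all $n\in\N$. By transitivity there are a cylinder $[z_0]_{d_0}$ and numbers $k_{F'}\ge0$ with $[z_0]_{d_0}\subseteq S^{k_{F'}}U_{F'}$ for all $F'$. Then
\[
F_\ell([z_0]_{d_0},n)\subseteq F_\ell(U_{F'},n+k_{F'})\qquad\text{for all }n\in\N,
\]
so the left side never contains $F'$. As $F$ is sensitive, it follows that $F=F_\ell([z_0]_{d_0},n_0)$ for some $n_0$. Define
\[
C:=\{(z,d,n) : F_\ell([z_0]_{d_0},n_0)\subseteq F_\ell([z]_d,n)\}.
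\]
If $u$ is $m$-complete and $m\ge d+n+\ell$, then $v\in F_\ell([z]_d,n)$ holds exactly when $u$ contains occurrences of $z[-d,d]$ and of $v$ centered at some $x_1$ and at $x_1+n$. So $C$ is a clock defined by a fixed formula. Its parameters are $\ell$, $d_0$, $n_0$ and the center of an occurrence of $z_0[-d_0,d_0]$.

Let $U$ be open, $z\in U$ and $v\in F$. For all large $d$ we have $[z]_d\subseteq U$. Since $F$ is sensitive, $n=\tau(z,d)$ is defined, and $\tau(\cdot,d)$ is constant on $[z]_d$. Because $v\in F_\ell([z]_d,n)$, some $z'\in[z]_d$ satisfies $z'[n-\ell,n+\ell]=v$. Hence $F$ is steerable.
\end{proof}

\subsection{Waiting for a close approach}
Let $A\subseteq Z$. An \textbf{entrance point} of $A$ is a point $z\in A$ such that $S^{-i}z\notin A$ for all $i\ge1$.

\begin{lem}\label{lem:entrance}
Let $Z$ be infinite and minimal, let $V_0\supseteq V_1\supseteq\cdots$ be subsets of $Z$, and suppose that $C=\{(z,d,n):S^nz\in V_d\}$ is a clock. If $A=\bigcap_dV_d$ has $r$ distinct entrance points, then some set of size $r$ is steerable by $C$.
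\end{lem}

\begin{proof}
Let $z_1,\dots,z_r$ be these points. Choose $\ell$ such that the words $z_j[-\ell,\ell]$ are distinct. Given a nonempty open set $U$ and an index $j$, minimality gives $N\ge0$ with $S^{-N}z_j\in U$. For all large $d$, none of the points $S^{-i}z_j$ with $1\le i\le N$ lies in $V_d$, whereas $z_j$ does. Hence $\tau(S^{-N}z_j,d)=N$, and the word read at that time is $z_j[-\ell,\ell]$.
\end{proof}

A \textbf{branching point} of $Z$ is a point $z$ such that $z[-d,-1]$ is right special for all $d$. By compactness, this means that some $z'\in Z$ agrees with $z$ at all negative positions and differs from it at $0$. A \textbf{first branching point} is an entrance point of the set of branching points.

\begin{prop}\label{prop:three}
For every decidable theory $\cT$ there is $K$ such that the following hold whenever $\cN_{w,w'}\models\cT$ and $Z\subseteq\Omega(w)\times\Omega(w')$ is infinite and transitive.
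\begin{enumerate}
\item[(a)] Every sensitive set of $Z$ has at most $K$ elements.
\item[(b)] If $Z$ is minimal and its projection $X$ to the first coordinate is infinite, then every fiber of $Z\to X$ has at most $K$ elements.
\item[(c)] If $Z$ is minimal, then it has at most $K$ first branching points.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:sens} and Proposition~\ref{prop:bound}.

For (b), fix $a\in X$ and let $V_d:=\{(x,y)\in Z : x[-d,d]=a[-d,d]\}$. The associated clock is defined by a fixed formula. It compares the first coordinates of two factors, and its parameter is the center of a factor whose first coordinate is $a[-m,m]$. The set $\bigcap_dV_d$ is the fiber over $a$. Since $X$ is infinite and minimal, $a$ is not periodic, so every point of this fiber is an entrance point.

For (c), let $V_d$ be the set of $z$ such that $z[-d,-1]$ is right special. The associated clock is defined by the formula saying that the factor of length $d$ ending just before $x+n$ occurs in $u$ followed by two different letters.

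In both cases we conclude by Lemma~\ref{lem:entrance} and Proposition~\ref{prop:bound}. Only three formulas were used, so one $K$ serves for all three parts.
\end{proof}

\section{The structure theorems}\label{sec:structure}

The next lemma is a form of results of Auslander \cite{Aus2} and of Shao, Ye and Zhang \cite{SYZ}. Its proof uses the method of McMahon \cite{McM}.

\begin{lem}\label{lem:fiber}
Let $X$ be an infinite minimal subshift with maximal equicontinuous factor $\pi$, and let $y_1,\dots,y_r$ lie in one fiber of $\pi$. Then $\{y_j[-\ell,\ell]:1\le j\le r\}$ is sensitive for every $\ell$.
\end{lem}

\begin{proof}
We first prove the following claim. If $\pi(y)=\pi(y')$, if $V$ is an open neighborhood of $y'$ and if $U$ is open and nonempty, then there is $k\in\Z$ with $S^ky\in V$ and $U\cap S^{-k}U\ne\emptyset$.

Fix an invariant probability measure $\mu$ on $X$. It has full support by minimality. Let $W\subseteq X\times X$ be the closure of $\bigcup_{k\in\Z}\{S^ky\}\times S^kU$, and set $W_x:=\{x':(x,x')\in W\}$. Then $W_{Sx}=SW_x$. Since $W$ is compact, every open set containing $W_x$ also contains $W_{x'}$ for all $x'$ near $x$. Therefore $\mu(W_{x'}\setminus W_x)\to0$ as $x'\to x$. So $x\mapsto\mu(W_x)$ is upper semicontinuous and invariant, and hence constant by minimality. It follows that $\mu(W_{x'}\triangle W_x)\to0$ as $x'\to x$.

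Thus $x\mapsto 1_{W_x}$ is a continuous map to $L^2(\mu)$ that intertwines $S$ with a unitary operator. By Fact~\ref{fact:mef}(b), $\mu(W_y\triangle W_{y'})=0$. As $U\subseteq W_y$, the open set $U\setminus W_{y'}$ is null and therefore empty. So the open set $V\times U$ meets $W$, and hence meets some $\{S^ky\}\times S^kU$. This proves the claim.

Now let $U_0$ be open and nonempty, and set $V_j:=[y_j]_\ell$. By the claim we can successively choose $k_1,\dots,k_r$ such that $S^{k_j}y_1\in V_j$ and
\[
U_j:=U_{j-1}\cap S^{-k_j}U_{j-1}\neq\emptyset .
\]
Take $x\in U_r$. The set $\bigcap_jS^{-k_j}V_j$ is open and contains $y_1$, so it contains $S^nx$ for some $n\in\N$. Then $S^{k_j}x\in U_0$ and $S^n(S^{k_j}x)\in V_j$ for every $j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $K\ge1$ from Proposition~\ref{prop:three}. A finite minimal subshift is itself a rotation, and so is an ergodic measure with finite support. We may therefore assume that the subshifts below are infinite.

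For (i), suppose that a fiber of $\pi:X\to G$ contains $K+1$ points. For large $\ell$, Lemma~\ref{lem:fiber} gives a sensitive set of size $K+1$, contradicting Proposition~\ref{prop:three}(a). The bound on $\dim G$ follows from Fact~\ref{fact:hur}.

For (ii), let $Z$ be the support of the ergodic measure $\nu$. Suppose that, for $g$ in a set of positive measure, $\nu_g$ is not supported on $K$ points. There are only countably many finite sets of words. So we can find $\ell$ and distinct words $v_0,\dots,v_K\in L_{2\ell+1}(Z)$ such that the functions $f_j(g):=\nu_g(B_j)$, where $B_j:=\{z:z[-\ell,\ell]=v_j\}$, satisfy $\int\prod_jf_j>0$.

Let $U\subseteq Z$ be open and nonempty, and set $h(g):=\nu_g(U)$. Then
\[
\iint h(g)\prod_jf_j(g+t)\,dg\,dt=\nu(U)\int\prod_jf_j>0 .
\]
Hence there is $t$ at which all the continuous functions $c_j(t):=\int h(g)f_j(g+t)\,dg$ are positive. They exceed some $\delta>0$ on a neighborhood of $t$, and $n\alpha$ lies in this neighborhood for a set of $n$ of positive density. By Fact~\ref{fact:kvn} there is $n\in\N$ with $\nu(U\cap S^{-n}B_j)>0$ for all $j$. Thus $\{v_0,\dots,v_K\}$ is sensitive, which again contradicts Proposition~\ref{prop:three}(a).
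\end{proof}

\begin{proof}[Proof of Theorem B]
Let $Z$ be a minimal subshift of $X\times Y$. It projects onto $X$, and by Proposition~\ref{prop:three}(b) the fibers of this projection have at most $K$ elements. Let $\pi:Y\to G$ be the maximal equicontinuous factor, with rotation $\alpha$. Set
\[
Z':=\{(x,\pi(y)):(x,y)\in Z\},\qquad H:=\{h\in G : Z'+h=Z'\},
\]
where $G$ acts on the second coordinate. The set $Z'$ is minimal under $(x,g)\mapsto(Sx,g+\alpha)$, and so are its translates. If $(x,g)$ and $(x,g')$ lie in $Z'$, then $Z'+(g'-g)$ meets $Z'$, and therefore equals it. So the fibers of $Z'\to X$ are cosets of $H$, and $|H|\le K$.

Let $\chi$ be a character of $G$ that is trivial on $H$. Then $f(x):=\chi(g)$ for $(x,g)\in Z'$ is a well-defined function on $X$. Its graph is compact, so it is continuous, and $f(Sx)=\chi(\alpha)f(x)$. Such characters form a subgroup of index $|H|$ in the dual of $G$. By Fact~\ref{fact:mef}(a), $E(X)\cap E(Y)$ has index at most $K$ in $E(Y)$. The other half follows by exchanging $w$ and $w'$.
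\end{proof}

When there are no eigenvalues other than $1$, we can store arbitrary numbers.

\begin{cor}\label{cor:mult}
If $\Omega(w)$ contains an infinite minimal subshift $X$ with $E(X)=\{1\}$, then $\cN_w$ defines multiplication.
\end{cor}

\begin{proof}
The factor $\pi$ has a single fiber. By Lemmas~\ref{lem:fiber} and~\ref{lem:sens}, every $L_{2\ell+1}(X)$ is steerable by a clock defined by $\theta_1$. Let $R\subseteq\{0,\dots,M\}^2$ and fix $x\in X$. Since $x$ is not periodic, for some $\ell$ the words $v_i:=x[i-\ell,i+\ell]$ with $0\le i\le M$ are distinct. Apply Lemma~\ref{lem:store} to $\{(v_i,v_j):(i,j)\in R\}$, in a word $u$ that contains $x[-\ell,M+\ell]$ with $x(0)$ at position $s$. Then
\[
R=\{(i,j): i,j\le M\text{ and }u\models\varphi(s+i,s+j,\bar q)\}.
\]
So one formula of $\cN_w$ defines every finite binary relation on $\N$ as its parameters vary. Now $ab=c$ holds if and only if some relation $R$ defined by this formula contains $(b,c)$ and has the property that each $(i,j)\in R$ either equals $(0,0)$ or satisfies $(i-1,j-a)\in R$.
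\end{proof}

\section{Beyond Sturmian words}\label{sec:applications}

The positive halves of Theorem C come from the following result.

\begin{fact}[{\cite[Theorem B]{HMOSSS}}]\label{fact:source}
The common theory of the structures $\mathcal R_\gamma=(\R,<,+,\Z,\gamma\Z)$, for irrational $\gamma\in(0,1)$, is decidable.
\end{fact}

Identify $n\in\N$ with $n\gamma$. Suppose that finitely many words are definable in $\mathcal R_\gamma$ with real parameters. Letting $\gamma$ and the parameters vary in the defining formulas gives a class of structures whose theory is decidable by Fact~\ref{fact:source}. So the expansion of $(\N,<,+)$ by these words is tame. In particular this applies to every coding of the rotation by $\gamma$ by finitely many arcs.

\subsection{Rotations of tori}

\begin{lem}\label{lem:boundary}
Let $d\ge2$, let $1,\alpha_1,\dots,\alpha_d$ be linearly independent over $\Q$, and let $B\subseteq\T^d$ be semialgebraic of dimension $d-1$. Then there are infinitely many $\eta\in B$ such that $\eta-n\alpha\notin B$ for all $n\ge1$.
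\end{lem}

\begin{proof}
Set $\Gamma:=\Z\alpha+\Z^d\subseteq\R^d$. We first note that $\Gamma\cap V$ is discrete for every proper linear subspace $V$ of $\R^d$. Consider the linear map $\psi(n,m):=n\alpha-m$ on $\R\times\R^d$, whose kernel is spanned by $(1,\alpha)$. Let $W$ be the real span of $\Z^{d+1}\cap\psi^{-1}(V)$. It is a proper rational subspace, so it does not contain $(1,\alpha)$. Hence $\psi$ is injective on $W$, and $\Gamma\cap V=\psi(\Z^{d+1}\cap W)$ is discrete.

Let $D\subseteq[0,1]^d$ be the preimage of $B$. It is contained in the union of the zero sets of irreducible real polynomials $f_1,\dots,f_s$. We may assume that $f_1$ vanishes on a cell $D_0\subseteq D$ of dimension $d-1$. If $\gamma\in\Gamma$ and $f_i(\cdot+\gamma)$ is not proportional to $f_1$, then these two polynomials are coprime, so their common zeros have dimension at most $d-2$. There are countably many such sets of common zeros, and $d-1\ge1$. By the Baire category theorem, uncountably many $\eta\in D_0$ lie in none of them.

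Fix such an $\eta$, and suppose that $\eta+n\alpha\in B$. Then $\eta+\gamma\in D$ for some $\gamma\in(n\alpha+\Z^d)\cap[-1,1]^d$. By the choice of $\eta$, some $f_i(\cdot+\gamma)$ is proportional to $f_1$. If $\gamma$ and $\gamma'$ both have this property for the same $i$, then comparing terms of top degree shows that $\gamma-\gamma'$ lies in
\[
V_i:=\{v\in\R^d : f_i(\cdot+v)=f_i\}.
\]
This is a linear subspace, because a polynomial identity in $t$ that holds for all $t\in\Z$ holds for all $t\in\R$. It is proper since $f_i$ is not constant. By the first paragraph only finitely many $\gamma$ occur, and hence only finitely many $n$.

So uncountably many orbits meet $B$ in a nonempty finite set. The earliest point of $B$ on each of them is as required.
\end{proof}

\begin{proof}[Proof of Theorem C(i)]
One implication was noted after Fact~\ref{fact:source}. For the other, let $O_a$ be the interior of the closure of the interior of $c^{-1}(a)$. These sets are semialgebraic, open and pairwise disjoint, and their union is dense. Each is the interior of its closure. By the continuity assumption, $\rho+n\alpha\in O_{w(n)}$ for all $n\in\N$.

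Let $H$ be the closed subgroup of translations that preserve every $O_a$. The quotient $\T^d/H$ is a torus, and the quotient map is given by an integer matrix. So the images of the $O_a$ have the same properties, and the image of $\alpha$ again has dense multiples. We may therefore assume that $H$ is trivial. If now $d\le1$, then $w$ is constant or codes a circle rotation by finitely many arcs, and we are done. We assume $d\ge2$ and show that $\cN_w$ is not tame.

Let $B:=\T^d\setminus\bigcup_aO_a$. Since $H$ is trivial, at least two of the $O_a$ are nonempty. So $B$ disconnects the torus and has dimension $d-1$. Each point of $B$ lies in the closures of at least two of the $O_a$, since otherwise it would be interior to one of these closures.

Let $X$ be the closure of the set of two-sided itineraries of points whose orbits avoid $B$. Such points are dense. A factor of such an itinerary is read on a nonempty open set, which every orbit visits with bounded gaps. Hence $X$ is minimal and $X\subseteq\Omega(w)$. Say that $x\in X$ \textbf{lies over} $\eta$ if $\eta+n\alpha\in\overline{O_{x(n)}}$ for all $n\in\Z$. By compactness every $x\in X$ lies over some point. If $x$ lies over $\eta$ and $\eta+n\alpha\in O_a$, then $x(n)=a$.

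Suppose that $x$ and $x'$ lie over $\eta$ and $\eta'$, and agree at all sufficiently negative positions. For such $n$, if $\eta+n\alpha\in O_a$, then $\eta'+n\alpha\in\overline{O_a}$. Backward orbits are dense, so $O_a+(\eta'-\eta)$ is contained in $\overline{O_a}$, and hence in $O_a$. By symmetry $\eta'-\eta\in H$, that is, $\eta=\eta'$.

Now take $\eta\in B$ as in Lemma~\ref{lem:boundary}, and letters $a\ne b$ with $\eta\in\overline{O_a}\cap\overline{O_b}$. Approaching $\eta$ from $O_a$ and from $O_b$ gives $x,x'\in X$ over $\eta$ with $x(0)=a$ and $x'(0)=b$. They agree at all negative positions, so $x$ is a branching point. Suppose that $S^{-n}x$ is a branching point for some $n\ge1$. Then some $x''\in X$ agrees with $x$ before $-n$ and differs from it at $-n$. By the previous paragraph $x''$ lies over $\eta$, which forces $\eta-n\alpha\in B$, a contradiction. So $x$ is a first branching point.

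Different $\eta$ give different $x$. Thus $X$ has infinitely many first branching points, and $\cN_w$ is not tame by Proposition~\ref{prop:three}(c).
\end{proof}

\subsection{Several Sturmian words}

\begin{proof}[Proof of Theorem C(ii)]
The subshift of a Sturmian word of slope $\alpha$ is infinite and minimal, and its eigenvalues form the infinite cyclic group generated by $e^{2\pi i\alpha}$. Suppose that the expansion is tame. By Theorem B, for every $j$ some nonzero multiple of $\alpha_j$ lies in $\Z+\Z\alpha_1$. So the span is two-dimensional.

Conversely, suppose that the span is two-dimensional. Then there are an irrational $\gamma\in(0,1)$ and integers $p_j$, $s_j$ and $q\ge1$ with $\alpha_j=p_j\gamma+s_j/q$. The fractional part of $n\alpha_j$ is definable in $\mathcal R_\gamma$ from $n\gamma$, using the residue of $n$ modulo $q$. So all the words are definable in $\mathcal R_\gamma$ with real parameters, and the remark after Fact~\ref{fact:source} applies.
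\end{proof}

\subsection{Interval exchanges}
Let $0<a<b<1$, and let $T$ be the map of $[0,1)$ that translates the intervals $[0,a)$, $[a,b)$ and $[b,1)$ so as to reverse their order. \textbf{Keane's condition} says that the orbits of $a$ and $b$ are infinite and disjoint. It implies that the itineraries generate an infinite minimal subshift $X$, which is $\Omega(w)$ for every itinerary $w$ \cite{Keane}. The computation of eigenvalues below is a standard one; compare \cite{CDK}.

\begin{proof}[Proof of Theorem C(iii)]
By Corollary~\ref{cor:mult} it suffices to show that $E(X)=\{1\}$. For $t\in[0,1]$, let $t^+$ and $t^-$ be the limits in $X$ of the two-sided itineraries of points approaching $t$ from the right and from the left, where these make sense. Set $a':=T(a)=1-b$. Then
\[
Sa^+=(a')^+,\qquad Sa^-=1^-,\qquad S1^-=(a')^-.
\]
The discontinuities of $T$ are $a$ and $b$, those of $T^{-1}$ are $T(a)$ and $T^2(b)$, and $0=T(b)$. So by Keane's condition, $a^+$ and $a^-$ agree at all negative positions, while $(a')^+$ and $(a')^-$ agree at all nonnegative positions.

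Let $f$ be a continuous eigenfunction with eigenvalue $\lambda$. Since $|f(S^nx)-f(S^nx')|$ does not depend on $n$, uniform continuity gives $f(x)=f(x')$ whenever $x$ and $x'$ agree on a half-line. Therefore
\[
\lambda^2f(a^-)=f((a')^-)=f((a')^+)=\lambda f(a^+)=\lambda f(a^-),
\]
and $\lambda=1$.

Now fix an irreducible permutation that is not a rotation. Almost every exchange with this permutation satisfies Keane's condition \cite{Keane}, and is weakly mixing for Lebesgue measure by the theorem of Avila and Forni \cite{AF}. A continuous eigenfunction of its subshift gives a measurable eigenfunction of the exchange. So again $E(X)=\{1\}$.
\end{proof}

\subsection{Polynomial orbits}

\begin{cor}\label{cor:poly}
Let $P$ be a real polynomial of degree $k\ge2$ with irrational leading coefficient, and let $I\subseteq\T$ be an arc of length strictly between $0$ and $1$. Set $w(n):=1_I(P(n))$. Then $\cN_w$ is not tame.
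\end{cor}

\begin{proof}
Let $\alpha$ be $k!$ times the leading coefficient, and define $T:\T^k\to\T^k$ by
\[
T(y_1,\dots,y_k):=(y_1+\alpha,\,y_2+y_1,\,\dots,\,y_k+y_{k-1}).
\]
This map is minimal and is ergodic for Haar measure, and its Kronecker factor is the coordinate $y_1$; see \cite{Fur}. For a suitable $y$, the last coordinate of $T^ny$ is $P(n)$ for all $n$.

Let $\Phi(y):=\big(1_I((T^ny)_k)\big)_{n\in\Z}$, and let $\nu$ be the image of Haar measure under $\Phi$. Then $\nu$ is ergodic. A word of positive measure is read on a set with nonempty interior, so $\nu$ is supported on $\Omega(w)$.

If $\Phi(y)=\Phi(y+(0,\dots,0,t))$, then $1_I(s)=1_I(s+t)$ for a dense set of $s$, so $t=0$. Thus $\Phi$ is injective in $y_k$ when the other coordinates are fixed. By Fubini's theorem, the distribution of $\Phi$ conditioned on $y_1$ has no atoms. The Kronecker factor of $\nu$ is a function of $y_1$, so the measures $\nu_g$ are averages of these distributions and have no atoms either. Now apply Theorem A(ii).
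\end{proof}

\section{Conclusion and Outlook}

\subsection{Sufficient conditions}
The conditions in Theorem A are necessary, but they are not sufficient. A pair of Sturmian words with independent slopes generates an at most four-to-one extension of a rotation of $\T^2$, and it is not tame by Theorem C(ii). We do not have a characterization of all tame uniformly recurrent words. Linearly recurrent words are a natural test case. Is such a word tame exactly when the sizes of the sets $F_d([z]_d,n)$ are bounded independently of $z$, $d$ and $n$?

\subsection{Factor complexity}
Our arguments use arbitrarily long gaps between markers, so they give no rate of growth for the number of factors. We leave it as an open question whether the factor complexity of every tame word is bounded by a polynomial.

\begin{thebibliography}{99}

\bibitem{Aus} J. Auslander, \emph{Minimal flows and their extensions}, North-Holland, 1988.

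\bibitem{Aus2} J. Auslander, A group theoretic condition in topological dynamics, \emph{Topology Proc.} 28 (2004), 327--334.

\bibitem{AF} A. Avila and G. Forni, Weak mixing for interval exchange transformations and translation flows, \emph{Ann. of Math.} 165 (2007), 637--664.

\bibitem{toric} V. Berth\'e, T. Karimov, J. Nieuwveld, J. Ouaknine, M. Vahanwala and J. Worrell, The monadic theory of toric words, \emph{Theoret. Comput. Sci.} 1025 (2025).

\bibitem{BKV} V. Berth\'e, T. Karimov and M. Vahanwala, Automata on $S$-adic words, arXiv:2506.17460.

\bibitem{Bes} A. B\`es, Undecidable extensions of B\"uchi arithmetic and Cobham--Sem\"enov theorem, \emph{J. Symbolic Logic} 62 (1997), 1280--1296.

\bibitem{BGG} E. B\"orger, E. Gr\"adel and Y. Gurevich, \emph{The classical decision problem}, Springer, 1997.

\bibitem{BH} V. Bruy\`ere and G. Hansel, Bertrand numeration systems and recognizability, \emph{Theoret. Comput. Sci.} 181 (1997), 17--43.

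\bibitem{BHMV} V. Bruy\`ere, G. Hansel, C. Michaux and R. Villemaire, Logic and $p$-recognizable sets of integers, \emph{Bull. Belg. Math. Soc.} 1 (1994), 191--238.

\bibitem{Buechi} J. R. B\"uchi, Weak second-order arithmetic and finite automata, \emph{Z. Math. Logik Grundlagen Math.} 6 (1960), 66--92.

\bibitem{CCDO} O. Carton, J.-M. Couvreur, M. Delacourt and N. Ollinger, Linear recurrence sequence automata and the addition of abstract numeration systems, arXiv:2406.09868.

\bibitem{CDK} J. Chaika, D. Damanik and H. Kr\"uger, Schr\"odinger operators defined by interval-exchange transformations, \emph{J. Mod. Dyn.} 3 (2009), 253--270.

\bibitem{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem{Fur} H. Furstenberg, \emph{Recurrence in ergodic theory and combinatorial number theory}, Princeton University Press, 1981.

\bibitem{HMOSSS} P. Hieronymi, D. Ma, R. Oei, L. Schaeffer, C. Schulz and J. Shallit, Decidability for Sturmian words, \emph{Log. Methods Comput. Sci.} 20 (2024), no. 3, paper 12.

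\bibitem{HS} P. Hieronymi and C. Schulz, A strong version of Cobham's theorem, \emph{Proc. STOC 2022}, 1172--1179.

\bibitem{HT} P. Hieronymi and M. Tychonievich, Interpreting the projective hierarchy in expansions of the real line, \emph{Proc. Amer. Math. Soc.} 142 (2014), 3259--3267.

\bibitem{HW} P. Hieronymi and E. Walsberg, Interpreting the monadic second order theory of one successor in expansions of the real line, \emph{Israel J. Math.} 224 (2018), 39--55.

\bibitem{HLY} W. Huang, P. Lu and X. Ye, Measure-theoretical sensitivity and equicontinuity, \emph{Israel J. Math.} 183 (2011), 233--283.

\bibitem{KNO} T. Karimov, J. Nieuwveld and J. Ouaknine, Rich sequences and decidability of arithmetic theories, arXiv:2609.20415.

\bibitem{Keane} M. Keane, Interval exchange transformations, \emph{Math. Z.} 141 (1975), 25--31.

\bibitem{Kon} J. Konieczny, Decidability of extensions of Presburger arithmetic by generalised polynomials, preprint, 2024.

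\bibitem{McM} D. McMahon, Relativized weak disjointness and relatively invariant measures, \emph{Trans. Amer. Math. Soc.} 236 (1978), 225--237.

\bibitem{SYZ} S. Shao, X. Ye and R. Zhang, Sensitivity and regionally proximal relation in minimal systems, \emph{Sci. China Ser. A} 51 (2008), 987--994.

\bibitem{Vil} R. Villemaire, The theory of $\langle\N,+,V_k,V_l\rangle$ is undecidable, \emph{Theoret. Comput. Sci.} 106 (1992), 337--349.

\end{thebibliography}

\end{document}
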